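\documentclass[12pt]{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}

\numberwithin{equation}{section}
\numberwithin{lemma}{section}
\numberwithin{theorem}{section}
\numberwithin{remark}{section}
\numberwithin{definition}{section}

\title{Conjugate points, stable pulses, and homoclinic snaking for the Swift--Hohenberg equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
For the cubic--quintic Swift--Hohenberg equation on $\mathbb{R}$, we construct pulses and count their conjugate points in a single argument. We show that the Maxwell points form an analytic curve and that, apart from isolated values of the cubic coefficient, each Maxwell point lies in an open pinning interval on which the equation has exponentially stable pulses with any sufficiently large number of oscillations. For moderate values of this coefficient we also obtain unbounded branches of pulses with infinitely many folds. No transversality hypothesis or computer assistance is used, and the results apply arbitrarily close to onset, where the pinning interval is expected to be exponentially small.
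\end{abstract}

\section{Introduction}\label{introduction}

For parameters $\mu,\nu>0$, we study the cubic--quintic Swift--Hohenberg equation
\begin{equation}\label{sh}
u_t=-(1+\partial_x^2)^2u-\mu u+\nu u^3-u^5;\quad (x,t)\in\mathbb{R}\times\mathbb{R}_+ .
\end{equation}
Its stationary solutions satisfy
\begin{equation}\label{ode}
u''''+2u''+F'(u)=0;\quad F(u)=u^2P(u^2),\quad P(y)=\frac{1+\mu}{2}-\frac{\nu}{4}y+\frac16y^2 .
\end{equation}
Equation (\ref{sh}) is the $L^2$ gradient flow of the {\it action} $\int(\frac12u''^2-u'^2+F(u))dx$, and (\ref{ode}) conserves the Hamiltonian
\begin{equation*}
H=u'u'''-\tfrac12u''^2+u'^2+F(u).
\end{equation*}
We place one standing assumption on the parameters.

\medskip
{\bf (A)} The number $\gamma:=\min P=\frac{1+\mu}{2}-\frac{3\nu^2}{32}$ is positive.
\medskip

This says that $0$ has lower energy than any other constant state. It holds for all $\mu>0$ if $\nu\le4/\sqrt3$.

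Equation (\ref{sh}) is a standard model for localized patterns. Computations show that near a {\it Maxwell point}, where a periodic pattern has the same energy as the zero state, there is an interval of values of $\mu$ on which patches of pattern of arbitrary width are stationary and stable. They also show branches of such patches that fold back and forth indefinitely. These phenomena are called {\it pinning} and {\it homoclinic snaking}, and our goal is to prove that they occur. We begin with some terminology.

\begin{definition}
A {\it pulse} is a non-trivial solution of (\ref{ode}) that tends to $0$, with its derivatives, as $x\to\pm\infty$. A {\it roll} is a solution that decreases from a maximum $a>0$ to the next critical point, with value $-a$, over some distance $X$, and satisfies $u(x+X)=-u(x)$. A {\it front} is a solution that tends to $0$ as $x\to-\infty$ and approaches a roll as $x\to+\infty$. We call $(\mu,\nu)$ a {\it Maxwell point} if there is a roll with $H=0$ whose action over a period is $0$.
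\end{definition}

The stability of a pulse $u$ is governed by the self-adjoint operator
\begin{equation*}
\mathcal{L}=\partial_x^4+2\partial_x^2+F''(u(x)),
\end{equation*}
whose negative eigenvalues correspond with growing modes. In the framework of \cite{Howard2020}, such eigenvalues are counted by a Maslov index, which for fourth-order operators reduces to a count of the following points.

\begin{definition}
Let $u$ be a pulse or a front. We say that $x_*\in\mathbb{R}$ is a {\it conjugate point} if some non-trivial solution of $\mathcal{L}v=0$ that decays as $x\to-\infty$ satisfies $v(x_*)=v'(x_*)=0$.
\end{definition}

Our first result identifies the Maxwell points.

\begin{theorem}\label{maxwell-theorem}
There exist $\nu_*\in(7,15]$ and a real-analytic function $\mu_M:(0,\nu_*)\to(0,\infty)$ so that the Maxwell points satisfying {\bf (A)} are precisely the points $(\mu_M(\nu),\nu)$. At each of them, the roll with $H=0$ and zero action is unique up to translation, and it is hyperbolic in the level set $H=0$. Moreover, $\gamma\to0$ along this curve as $\nu\to\nu_*$.
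\end{theorem}

The main theorem is the following.

\begin{theorem}\label{main-theorem}
There is a set $\mathcal{E}\subset(0,\nu_*)$, with only finitely many points in $[\epsilon,\nu_*)$ for each $\epsilon>0$, that has the following property. For each $\nu\in(0,\nu_*)\backslash\mathcal{E}$ there exists $\delta>0$ so that whenever $|\mu-\mu_M(\nu)|<\delta$:
\begin{enumerate}
\item Equation (\ref{ode}) has a front with no conjugate points.
\item There exist $\vartheta>0$ and $K_0$ so that for every integer $K\ge K_0$, (\ref{ode}) has a pulse with exactly $K$ local extrema at which $|u|>\vartheta$. This pulse is even if $K$ is odd, and odd if $K$ is even.
\item These pulses have no conjugate points. For each of them, $0$ is a simple eigenvalue of $\mathcal{L}$, and the rest of the spectrum lies in $[c,\infty)$ for some $c>0$. Consequently, any solution of (\ref{sh}) that starts sufficiently close to the pulse in $H^2(\mathbb{R})$ converges at an exponential rate to one of its translates.
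\end{enumerate}
\end{theorem}

When {\bf (A)} holds for all $\mu\ge0$, we can also follow branches of pulses globally.

\begin{theorem}\label{snaking-theorem}
Let $\nu\in(0,4/\sqrt3)\backslash\mathcal{E}$. For every sufficiently small $\mu_1>0$ there is a continuous curve
\begin{equation*}
[0,\infty)\ni s\mapsto(\mu(s),u_s)\in[\mu_1,\nu^2/4)\times H^4(\mathbb{R})
\end{equation*}
of even pulses so that $\mu(0)=\mu_1$, $\|u_s\|_{L^2}\to\infty$, and
\begin{equation*}
\liminf_{s\to\infty}\mu(s)<\limsup_{s\to\infty}\mu(s).
\end{equation*}
In particular, the curve crosses a fixed interval of values of $\mu$ infinitely often. The same is true for odd pulses.
\end{theorem}

\begin{remark}
The set $\mathcal{E}$ consists of the values $\nu$ for which, at the Maxwell point, the entire unstable manifold of the origin is made up of fronts of least action. We expect that it is empty, but we do not prove this. We also give no lower bound on $\delta$, and we do not show that the pulses of Theorem \ref{main-theorem} lie on the curves of Theorem \ref{snaking-theorem}. Our proof of Theorem \ref{maxwell-theorem} uses the evenness of $F$, and does not cover the quadratic--cubic equation.
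\end{remark}

The main difficulty is that the normal form of (\ref{ode}) near $(\mu,\nu)=(0,0)$ has no pinning at any finite order. We get around this by analytic continuation along the Maxwell curve. If $\mathcal{E}$ had an accumulation point in $(0,\nu_*)$, it would be the whole interval, whereas near $\nu_*$ an elementary estimate shows that the unstable manifold cannot consist of such fronts. The continuation requires the Maxwell roll to be unique and hyperbolic for every $\nu<\nu_*$, and we obtain this from a joint convexity of the action in the amplitude and the shape of the roll.

We turn now to earlier work. Pinning was proposed by Pomeau \cite{Pomeau1986}, and was explained in terms of a heteroclinic tangle in \cite{CRT2000, WC1999}. For (\ref{sh}), stable localized patterns and snaking were found numerically in \cite{BK2007, SB1996}. The rigorous theory of Beck, Knobloch, Lloyd, Sandstede, and Wagenknecht \cite{BKLSW2009} derives snaking from hypotheses on a family of fronts, and Makrides and Sandstede \cite{MS2019} derive the stability of the pulses from hypotheses on the spectra of those fronts. Near onset, the pinning interval has been computed by formal exponential asymptotics \cite{DMCK2011, KC2006}. Van den Berg, Duchesne, and Lessard \cite{BDL2025} gave computer-assisted proofs of snaking at particular parameter values. Among the analytical existence results, we mention the small pulses of \cite{GL1995}, the mountain pass solutions of \cite{SvdB2002}, and the local minimizers of \cite{KKV1998}, which require a potential with two wells of equal depth. To our knowledge, pinning, snaking, and stable pulses of arbitrary width have not previously been established for (\ref{sh}) without unverified hypotheses or computer assistance.

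On the spectral side, conjugate points were used in \cite{BCJLMS2018} to show that symmetric pulses of second-order gradient systems are unstable. Howard \cite{Howard2020} developed the count for general linear Hamiltonian systems on $\mathbb{R}$, including fourth-order potential systems, and Beck, Jaquette, and Pieper \cite{BJP2024} treated the Swift--Hohenberg equation. For fourth-order pulses the count itself has mainly been carried out by computer (see \cite{BJP2024, CDB2009}).

Several of our tools are borrowed. The variable $\rho$ of Section \ref{laps-section} is that of Peletier and Troy \cite{PT2001}, and the reduction to a twist map through a convex variational problem is due to van den Berg and Vandervorst \cite{vdBV2002}. The minimal sequences of Section \ref{fronts-section} are those of Aubry--Mather theory \cite{AL1983, Bangert1988}. Analyticity in a parameter has been used before to propagate the splitting of separatrices, for example in \cite{Xia1992}. We include proofs of what we need from these sources.

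In Section \ref{laps-section}, we set up the twist map and express the absence of conjugate points in terms of it. Theorem \ref{maxwell-theorem} is proved in Section \ref{maxwell-section}, and the set $\mathcal{E}$ is analyzed in Section \ref{fronts-section}. The last two sections contain the proofs of Theorems \ref{main-theorem} and \ref{snaking-theorem}.

\section{Laps and Conjugate Points}\label{laps-section}

Throughout this section we assume {\bf (A)}. Lemmas \ref{lap-lemma}--\ref{twist-lemma} use only that $F$ is even, analytic in $u$ and the parameters, and positive for $u\ne0$.

\subsection{The Twist Map}

For $a,b>0$, a {\it lap} from $a$ to $-b$ is a solution of (\ref{ode}) with $H=0$ on an interval $[0,X]$ so that
\begin{equation*}
u(0)=a,\quad u(X)=-b,\quad u'(0)=u'(X)=0,\quad u'<0\ \text{ on }(0,X).
\end{equation*}
Since $H=0$, we have $u''(0)=-\sqrt{2F(a)}$ and $u''(X)=\sqrt{2F(b)}$. If we regard $\rho=|u'|^{3/2}$ as a function of $u$, then $H=0$ becomes
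\begin{equation}\label{rho-ode}
\rho_{uu}=-\frac32\big(\rho^{-1/3}+F(u)\rho^{-5/3}\big),
\end{equation}
and the action becomes
\begin{equation*}
J(\rho)=\int_{-b}^a\Big(\frac29\rho_u^2-\rho^{2/3}+F(u)\rho^{-2/3}\Big)du .
\end{equation*}

\begin{lemma}\label{lap-lemma}
For each $a,b>0$ there is exactly one lap from $a$ to $-b$. Its action $S(a,b)$ is the minimum of $J$ over non-negative $\rho\in H^1_0(-b,a)$. If $(a,u'''(0))$ stays in a compact subset of $(0,\infty)\times\mathbb{R}$, then $b$ stays bounded.
\end{lemma}

\begin{proof}
The functional $J$ is coercive, weakly lower semicontinuous, and finite for a tent function, so it has a minimizer. Replacing $\rho$ with its concave envelope does not increase any of the three terms, so we can take the minimizer to be concave. It is then positive in $(-b,a)$, where it solves the Euler--Lagrange equation (\ref{rho-ode}), and $X=\int\rho^{-2/3}du$ is finite. Solving $u'=-\rho(u)^{2/3}$ gives a function on $(0,X)$ with $H=0$, and differentiating $H$ gives (\ref{ode}). Since $u''''+2u''$ is bounded, $u$ extends smoothly to $[0,X]$, and it is a lap.

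The right-hand side of (\ref{rho-ode}) is strictly increasing in $\rho$, so the difference of two solutions has no positive interior maximum. This gives uniqueness.

For the last claim, $\rho$ and $\rho_u$ are bounded at $u(x_0)$ for a small fixed $x_0>0$. By concavity, $\rho\le C(1+|u|)$ from there on, so that $\rho_{uu}\le-c(1+|u|)^{-1/3}$. Integrating twice, we see that $\rho$ vanishes within a bounded distance.
\end{proof}

\begin{lemma}\label{wronskian-lemma}
Let $u$ be a lap, let $v$ be the derivative at $u$ of a smooth family of solutions with $H=0$, and set $W=u'v'-u''v$.
\begin{enumerate}
\item If $W(0)>0$ and $W(X)>0$, then $W>0$ on $[0,X]$.
\item If $v(0)=v'(0)=v''(0)=0$ and $v'''(0)<0$, then $W(X)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The variation of $\rho$ at fixed $u$ is $z=\frac32W|u'|^{-1/2}$. By (\ref{rho-ode}), $z_{uu}=c(u)z$ with $c>0$. Unless $z\equiv0$, it follows that $z$ has neither a non-positive interior minimum nor a positive interior maximum. In the first case, $z\to+\infty$ at both ends, so $z>0$. In the second, $W=\frac13u''(0)v'''(0)x^3+O(x^4)$, so $z$ is positive near $x=0$ and tends to $0$ there. If $W(X)\le0$, then $z$ tends to $0$ or $-\infty$ as $x\to X$, and so has a positive interior maximum.
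\end{proof}

We denote partial derivatives of $S$ by subscripts.

\begin{lemma}\label{twist-lemma}
The function $S$ is symmetric, and analytic in $(a,b)$ and the parameters. It satisfies
\begin{equation}\label{twist}
S_1(a,b)=u'''(0),\quad S_2(a,b)=u'''(X),\quad S_{12}<0,
\end{equation}
and
\begin{equation}\label{submodular}
2S(a,b)>S(a,a)+S(b,b),\quad a\ne b .
\end{equation}
\end{lemma}

\begin{proof}
Symmetry follows from the evenness of $F$. Let $\mathcal{D}$ be the set of pairs $(a,w)$ for which the initial data $(a,0,-\sqrt{2F(a)},w)$ generate a lap. Since $u''\ne0$ at both ends of a lap, $\mathcal{D}$ is open, and $X$ and $b$ are analytic on it. If $v$ is the derivative of $u$ with respect to $-w$, then $W(X)=-u''(X)\partial_wb$, so $\partial_wb<0$ by Lemma \ref{wronskian-lemma}. Together with Lemma \ref{lap-lemma}, this shows that $(a,w)\mapsto(a,b)$ is an analytic diffeomorphism of $\mathcal{D}$ onto $(0,\infty)^2$.

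The first variation of the action of a lap is
\begin{equation*}
\big[u''\delta u'-(u'''+2u')\delta u\big]_0^X+\big(\tfrac12u''(X)^2+F(b)\big)\delta X .
\end{equation*}
Here $\delta u'(0)=0$ and $\delta u'(X)=-u''(X)\delta X$, so the terms with $\delta X$ cancel. This gives the first two relations in (\ref{twist}), and then $S_{12}=\partial_bw<0$. Integrating $S_{12}$ over the square with corners $(a,a)$ and $(b,b)$ gives (\ref{submodular}).
\end{proof}

We define the analytic, area-preserving map $T$ on $\mathcal{D}$ by
\begin{equation*}
T\big(a,S_1(a,b)\big)=\big(b,-S_2(a,b)\big).
\end{equation*}
Its orbits correspond with sequences of positive {\it amplitudes} $a_i$ that satisfy
\begin{equation}\label{recurrence}
S_2(a_{i-1},a_i)+S_1(a_i,a_{i+1})=0 .
\end{equation}
By (\ref{twist}), this is the condition under which consecutive laps, taken with alternating signs, join to form a solution of (\ref{ode}) with extrema $u(x_i)=(-1)^ia_i$. The rolls with $H=0$ correspond with the constant sequences, and so with the zeros of
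\begin{equation*}
f(a):=S_1(a,a).
\end{equation*}
Two consecutive amplitudes determine the sequence, and $S$ is symmetric, so we have the following reflection principle.

\medskip
{\bf (R)} If $a_{N+j}=a_N$ with $j=1$ or $j=2$, then the sequence extends so that $a_{2N+j-i}=a_i$ for all $i$. After a translation, the corresponding solution is odd if $j=1$ and even if $j=2$.
\medskip

The linearization of (\ref{recurrence}) can be written as
\begin{equation}\label{jacobi}
c_i(\xi_{i+1}-\xi_i)=c_{i-1}(\xi_i-\xi_{i-1})+e_i\xi_i,
\end{equation}
where $c_i=-S_{12}(a_i,a_{i+1})>0$ and
\begin{equation*}
e_i=S_{22}(a_{i-1},a_i)+S_{11}(a_i,a_{i+1})-c_{i-1}-c_i .
\end{equation*}
For a constant sequence $a_i=a$, we have $e_i=2f'(a)$.

\subsection{The Unstable Manifold}

For $\mu>0$, the origin is a saddle-focus for (\ref{ode}), with eigenvalues $\pm\eta\pm ik$, $\eta,k>0$. Its local unstable manifold lies in $H=0$ and is a graph $u''=\Psi(u,u')$, where $\Psi$ is odd, and analytic in $(u,u',\mu,\nu)$. The planar equation $u''=\Psi(u,u')$ has an unstable focus. A half-turn about this focus is a lap from a small $a>0$ to $-g(a)$, where $g$ is analytic at $0$ and
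\begin{equation*}
g'(0)=\Lambda:=e^{\pi\eta/k}>1 .
\end{equation*}
By Koenigs' linearization theorem, there is a unique function $\mathcal{K}(z)=z+O(z^2)$, analytic in $(z,\mu,\nu)$, with $g(\mathcal{K}(z))=\mathcal{K}(\Lambda z)$. For sufficiently negative $\tau$, we set $\alpha(\tau)=\mathcal{K}(\Lambda^\tau)$ and $\omega(\tau)=S_1(\alpha(\tau),\alpha(\tau+1))$. Here $\omega=O(\alpha)$. We extend these functions by the rule
\begin{equation*}
(\alpha(\tau+1),\omega(\tau+1))=T(\alpha(\tau),\omega(\tau)),
\end{equation*}
whenever the right-hand side is defined.

In this way, $\alpha$ and $\omega$ are analytic on an open set of triples $(\tau,\mu,\nu)$. For sufficiently negative $\tau$, locally uniformly in $(\mu,\nu)$, they are defined and $\alpha'(\tau)>0$. The solution with amplitudes $\alpha(\tau+i)$ tends to $0$ as $x\to-\infty$, and $\xi_i=\alpha'(\tau+i)$ solves (\ref{jacobi}).

\begin{lemma}\label{conjugate-lemma}
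Let $u$ be a pulse or a front with amplitudes $\alpha(\tau+i)$, $i\in\mathbb{Z}$. If $\xi_i=\alpha'(\tau+i)>0$ for all $i$, then $u$ has no conjugate points, and $\mathcal{L}\ge0$.
\end{lemma}

\begin{proof}
Let $v=\partial_\tau u$. Both $u'$ and $v$ solve the linearized equation and decay as $x\to-\infty$. Since $u'(x_i)=0$, we have $v(x_i)=(-1)^i\xi_i$, and so
\begin{equation*}
W(x_i)=\sqrt{2F(a_i)}\,\xi_i>0 .
\end{equation*}
By Lemma \ref{wronskian-lemma}, $W>0$ on $\mathbb{R}$. Hence the row vector $Y=(u',v)$ is a basis for the solutions that decay at $-\infty$, and there are no conjugate points.

For $p,q\in\mathbb{R}^2$, set $B(p,q)=(Y''p)(Y'q)-((Y'''+2Y')p)(Yq)$. The antisymmetric part of $B$ is constant in $x$ and vanishes at $-\infty$, so $B$ is symmetric. Given a real $\phi\in C_c^\infty(\mathbb{R})$, we use $W>0$ to define $p(x)$ by $\phi=Yp$ and $\phi'=Y'p$, and we set $\psi=Y''p$. Then $Yp'=0$ and $Y'p'=\phi''-\psi$. Using $B(p',p)=B(p,p')=\psi(\phi''-\psi)$, we compute
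\begin{equation*}
\frac{d}{dx}B(p,p)=\phi''^2-2\phi'^2+F''(u)\phi^2-(\phi''-\psi)^2 .
\end{equation*}
Integration gives $\langle\mathcal{L}\phi,\phi\rangle=\|\phi''-\psi\|_{L^2}^2\ge0$.
\end{proof}

\section{Proof of Theorem \ref{maxwell-theorem}}\label{maxwell-section}

In this section, $\mu$ can be any real number for which {\bf (A)} holds. Substituting $u=at$ and $\rho=a^{3/2}\varrho$ in $J$, we find $S(a,a)=a^2\sigma(a^2)$, where
\begin{equation}\label{sigma}
\sigma(y)=\min_\varrho\int_{-1}^1\Big(\frac29\varrho_t^2-\varrho^{2/3}+t^2P(yt^2)\varrho^{-2/3}\Big)dt .
\end{equation}
This is the action of a lap for the potential $u^2P(yu^2)$, so $\sigma$ is analytic for $y\ge0$. Differentiating, we have
\begin{equation}\label{f-sigma}
f(a)=a\big(\sigma(y)+y\sigma'(y)\big),\quad y=a^2 .
\end{equation}

\begin{lemma}\label{convexity-lemma}
We have $\sigma''>0$ on $[0,\infty)$, $\sigma'<0$ on $[0,3\nu/4]$, and $\sigma(y)\to\infty$ as $y\to\infty$. If $\mu>0$, then $\sigma(0)>0$.
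\end{lemma}

\begin{proof}
Since $P(y)=\frac16(y-\frac{3\nu}{4})^2+\gamma$, we have $P''=\frac13$ and $P'^2\le2PP''$. The Hessian of $(y,\varrho)\mapsto P(y)\varrho^{-2/3}$, evaluated on a vector $(\dot y,\dot\varrho)$, therefore satisfies
\begin{equation*}
\begin{aligned}
P''\varrho^{-2/3}\dot y^2-\frac43P'\varrho^{-5/3}\dot y\dot\varrho+\frac{10}{9}P\varrho^{-8/3}\dot\varrho^2
&\ge\Big(P''-\frac{2P'^2}{5P}\Big)\varrho^{-2/3}\dot y^2\\
&\ge\frac1{15}\varrho^{-2/3}\dot y^2 .
\end{aligned}
\end{equation*}
For $y$ in a bounded interval, the minimizers in (\ref{sigma}) are bounded by some constant $C$. On the convex set $0\le\varrho\le C$, the functional in (\ref{sigma}) minus $cy^2$ is jointly convex in $(y,\varrho)$ for some $c>0$. Minimization over $\varrho$ preserves convexity, so $\sigma''\ge2c$.

Evaluated at the minimizer, $\sigma'(y)=\int t^4P'(yt^2)\varrho^{-2/3}dt$, and this is negative for $y\le3\nu/4$. Next, set $I=\int_{-1}^1t^2P(yt^2)dt$ and $\varrho_0=\max\varrho$. Since $\int\varrho_t^2dt\ge2\varrho_0^2$, we have
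\begin{equation}\label{sigma-bound}
\sigma(y)\ge\frac49\varrho_0^2-2\varrho_0^{2/3}+I\varrho_0^{-2/3}\ge\Big(\frac43\sqrt I-2\Big)\varrho_0^{2/3}.
\end{equation}
The first inequality shows that $\sigma\to\infty$ as $I\to\infty$, and in particular as $y\to\infty$. Last, $\sigma(0)=\frac12\int((u''+u)^2+\mu u^2)dx$ over the corresponding lap.
\end{proof}

It follows that $\sigma$ has exactly one critical point $y_*$, that $y_*>3\nu/4$, and that $m:=\sigma(y_*)$ is analytic in the parameters. By (\ref{f-sigma}), a roll with $H=0$ and zero action corresponds with a point at which $\sigma=\sigma'=0$. The Maxwell points are thus the zeros of $m$, and at such a point the roll is unique, with amplitude
\begin{equation}\label{a-star}
a_*=\sqrt{y_*}>\sqrt{3\nu/4}.
\end{equation}
Moreover, $f'(a_*)=2y_*^2\sigma''(y_*)>0$. By (\ref{jacobi}), the fixed point $(a_*,0)$ of $T$ has multipliers $\lambda$ and $1/\lambda$ with $0<\lambda<1$, so the roll is hyperbolic.

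To describe the zero set of $m$, we set $\kappa=3\nu^2/32$ and $y=3\nu s/4$, so that
\begin{equation*}
P(yt^2)=\kappa(st^2-1)^2+\gamma .
\end{equation*}
We see that $m=m(\kappa,\gamma)$ is non-decreasing in $\kappa$, with $\partial_\gamma m>0$. Also,
\begin{equation*}
I=2\kappa\Big(\frac{s^2}{7}-\frac{2s}{5}+\frac13\Big)+\frac23\gamma\ge\frac{8}{75}\kappa+\frac23\gamma .
\end{equation*}
By (\ref{sigma-bound}), $m>0$ if $\gamma$ is sufficiently large or if $\nu\ge15$. In the other direction, the function $a\cos x$ on $[0,\pi]$ is admissible in Lemma \ref{lap-lemma}, and it gives
\begin{equation*}
\sigma(y)\le\pi\Big(\frac\mu4-\frac{3\nu}{32}y+\frac{5}{96}y^2\Big).
\end{equation*}
Hence $m<0$ if $\mu<27\nu^2/160$, and this is compatible with {\bf (A)} when $\nu^2<160/3$.

The set of $\nu$ for which $m<0$ for some $\gamma>0$ is therefore an open interval $(0,\nu_*)$, with $7<\nu_*\le15$. For $\nu$ in this interval, $m$ has exactly one zero $\mu_M(\nu)$. This zero is analytic in $\nu$, and $\mu_M(\nu)\ge27\nu^2/160>0$. For $\nu\ge\nu_*$ there is no zero. Finally, if $\gamma$ had a positive limit point $\gamma_\infty$ along the curve as $\nu\to\nu_*$, then $m$ would be negative at $\nu=\nu_*$, $\gamma=\gamma_\infty/2$, which contradicts the definition of $\nu_*$.
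\hfill$\square$

\section{Minimal Fronts and the Exceptional Set}\label{fronts-section}

\subsection{Minimal Sequences}

Let $\mu>0$, and suppose $\alpha'>0$ on $(-\infty,\tau_0+1)$, where $\tau_0\le+\infty$. We define $g$ and $h$ by
\begin{equation*}
g(\alpha(\tau))=\alpha(\tau+1),\quad h'(\alpha(\tau))=-\omega(\tau),\quad h(0)=0,
\end{equation*}
and we set $\mathcal{I}=\alpha((-\infty,\tau_0))$. For $a\in\mathcal{I}$ and $b>0$, we have
\begin{equation}\label{sign}
\partial_a\big(h(a)+S(a,b)\big)=S_1(a,b)-S_1(a,g(a)),
\end{equation}
which has the sign of $g(a)-b$. Also, $h(a)+S(a,g(a))=h(g(a))$, because the two sides have the same derivative and tend to $0$ with $a$. It follows that
\begin{equation}\label{calibration}
h(a)+S(a,b)\ge h(b),\quad a,b\in\mathcal{I},
\end{equation}
with equality only if $b=g(a)$.

For $R>0$, let $\mathcal{A}_R$ be the set of non-decreasing sequences $(a_i)_{i\in\mathbb{Z}}$ in $(0,R]$ with limits $0$ at $-\infty$ and $R$ at $+\infty$. On this set, we consider
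\begin{equation*}
\mathcal{S}=\sum_{\{i:\,a_i<R\}}S(a_i,a_{i+1}).
\end{equation*}

\begin{lemma}\label{minimizer-lemma}
Suppose $S(a,a)>0$ for $0<a<R$. Then $\mathcal{S}$ has a minimizer in $\mathcal{A}_R$. Any minimizer increases strictly until it reaches $R$, and there is a $\tau$ so that $a_i=\alpha(\tau+i)$ whenever $a_{i-1}<R$. If it never reaches $R$, then $S(R,R)=f(R)=0$. If it first reaches $R$ at $i=n$, and $S(R,R)=0$, then
\begin{equation}\label{endpoint}
S_2(a_{n-1},R)+f(R)\le0 .
\end{equation}
\end{lemma}

\begin{proof}
By (\ref{submodular}), all terms of $\mathcal{S}$ are positive. Fix $\epsilon\in\mathcal{I}$ with $\epsilon<R$, and shift the index so that $a_0\le\epsilon<a_1$. By (\ref{calibration}), the terms with $i<0$ have sum at least $h(a_0)$, with equality only for the backward orbit of $a_0$ under $g$. By (\ref{sign}), we can assume $a_0\ge g^{-1}(\epsilon)$. A minimizing sequence then has a termwise convergent subsequence, and Fatou's lemma applies. The limit has finite action, so it tends to $R$, and it is a minimizer.

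If a value below $R$ were repeated, deleting one copy would lower $\mathcal{S}$. Each term $a_i<R$ can therefore be varied in both directions, and this gives (\ref{recurrence}). Since the left tail is an orbit of $g$, we have $a_i=\alpha(\tau+i)$ as claimed. If $R$ is never reached, then finiteness of $\mathcal{S}$ gives $S(R,R)=0$, and the limit of (\ref{recurrence}) gives $f(R)=0$. For (\ref{endpoint}), we lower $a_n$ slightly and keep $a_{n+1}=R$.
\end{proof}

\subsection{The Splitting Function}

For parameters near a Maxwell point, the hyperbolic fixed point $(a_*,0)$ persists. Its local stable manifold is a graph $w=\tilde h'(a)$ over an open interval $U\ni a_*$, analytic in $a$ and the parameters, and we normalize $\tilde h(a_*)=0$. On this manifold, $T$ acts on amplitudes by an analytic contraction $\tilde g$ with $\tilde g'>0$. We take $U$ small enough that any orbit whose amplitudes remain in $U$ lies on this manifold, and that $e_i>0$ whenever $a_{i-1},a_i,a_{i+1}\in U$. For $\alpha(\tau)\in U$, we define the {\it splitting function}
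\begin{equation*}
G(\tau)=\tilde h'(\alpha(\tau))-\omega(\tau).
\end{equation*}

For the rest of this section, $\mu=\mu_M(\nu)$. Lemma \ref{minimizer-lemma} applies with $R=a_*$. A minimizer never reaches $a_*$, since $S_2(a,a_*)>0=f(a_*)$ for $a<a_*$, and this rules out (\ref{endpoint}). The minimizers are thus fronts with amplitudes $\alpha(\tau+i)$, $i\in\mathbb{Z}$, and we call the corresponding values of $\tau$ {\it minimal}.

\begin{definition}
We denote by $\mathcal{E}$ the set of $\nu\in(0,\nu_*)$ for which every $\tau\in\mathbb{R}$ is minimal.
\end{definition}

Suppose $\tau_*$ is minimal and $\alpha(\tau_*)\in U$. For $\tau$ near $\tau_*$, consider the sequence that agrees with $\alpha(\tau+i)$ for $i\le0$ and follows $\tilde g$ thereafter. It belongs to $\mathcal{A}_{a_*}$. Since $S(a_*,a_*)=0$, we have $\tilde h(a)=S(a,\tilde g(a))+\tilde h(\tilde g(a))$, as both sides have the same derivative. The action $A(\tau)$ of this sequence is therefore
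\begin{equation*}
A(\tau)=h(\alpha(\tau-n))+\sum_{i=-n}^{-1}S(\alpha(\tau+i),\alpha(\tau+i+1))+\tilde h(\alpha(\tau))
\end{equation*}
for any large $n$. It is continuous in $\nu$, and
\begin{equation}\label{A-prime}
A'(\tau)=\alpha'(\tau)G(\tau).
\end{equation}

\begin{lemma}\label{minimal-lemma}
The following hold.
\begin{enumerate}
\item If $\tau$ is minimal, then $\alpha'(\tau+i)>0$ for all $i$.
\item The set of pairs $(\tau,\nu)$ with $\tau$ minimal is closed in $\mathbb{R}\times(0,\nu_*)$.
\item If $\nu\notin\mathcal{E}$, then $G$ changes sign from negative to positive at some minimal $\tau_*$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first claim, we shift the index so that $a_0\in\mathcal{I}$. Suppose $\xi_0,\dots,\xi_{n-1}>0\ge\xi_n$. By minimality, the Hessian $M$ of $h(a_0)+\sum_{i=0}^nS(a_i,a_{i+1})$ with respect to $(a_0,\dots,a_n)$ is non-negative. For $\zeta=(\xi_0,\dots,\xi_{n-1},0)$, the linearized recurrence gives
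\begin{equation*}
(M\zeta,\zeta)=c_{n-1}\xi_{n-1}\xi_n\le0 .
\end{equation*}
Hence $M\zeta=0$. But the last entry of $M\zeta$ is $-c_{n-1}\xi_{n-1}\ne0$.

For the second claim, let $(\tau_k,\nu_k)\to(\tau,\nu)$ with $\tau_k$ minimal. A subsequence of the minimizers converges termwise to a non-decreasing sequence whose left tail is $\alpha(\tau+i)$. The minimal action is upper semicontinuous in $\nu$, by the continuity of $A$. By Fatou's lemma the limit is a minimizer, so $\tau$ is minimal.

For the third claim, let $\tau_*$ be minimal with $\alpha(\tau_*)\in U$. The analytic function $A$ has a local minimum at $\tau_*$. By (\ref{A-prime}), either $G$ changes sign there as claimed, or $G\equiv0$ near $\tau_*$. In the latter case $A$ is constant, and all nearby $\tau$ are minimal. If this happens for every such $\tau_*$, then the set of minimal $\tau$, which is invariant under integer shifts, is non-empty, open, and closed. Then $\nu\in\mathcal{E}$.
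\end{proof}

\subsection{Continuation along the Maxwell Curve}

\begin{lemma}\label{open-lemma}
If $\nu_0\in(0,\nu_*)$ is an accumulation point of $\mathcal{E}$, then $\mathcal{E}$ contains a neighborhood of $\nu_0$.
\end{lemma}

\begin{proof}
By Lemma \ref{minimal-lemma}, $\nu_0\in\mathcal{E}$. For $\nu=\nu_0$, the function $\alpha$ increases on $\mathbb{R}$ from $0$ to $a_*$, with $\alpha'>0$. Choose $\tau_1$ with $\alpha(\tau_1)\in U$. For all $\nu$ in an interval about $\nu_0$, we still have $\alpha'>0$ and $\alpha<a_*$ on $(-\infty,\tau_1+1]$, and $\alpha\in U$ on $[\tau_1,\tau_1+1]$.

For each $\tau\in[\tau_1,\tau_1+1]$, $G(\tau)$ is an analytic function of $\nu$ along the Maxwell curve, and it vanishes for $\nu\in\mathcal{E}$. It therefore vanishes on the whole interval about $\nu_0$. For all such $\nu$, we conclude that $\alpha(\tau+1)=\tilde g(\alpha(\tau))$ for $\tau\ge\tau_1$, so that $\alpha$ increases on $\mathbb{R}$ from $0$ to $a_*$, with $\alpha'>0$.

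Now (\ref{calibration}) holds with $\mathcal{I}=(0,a_*)$, and by continuity it holds for $b=a_*$ as well. Every sequence in $\mathcal{A}_{a_*}$ then has action at least $h(a_*)$, and each sequence $\alpha(\tau+i)$ has exactly this action. Hence $\nu\in\mathcal{E}$.
\end{proof}

\begin{lemma}\label{obstruction-lemma}
If $\gamma\le1/50$ at the Maxwell point, then $\nu\notin\mathcal{E}$.
\end{lemma}

\begin{proof}
Set $u_0=\sqrt{3\nu/4}$, and suppose $\nu\in\mathcal{E}$. By (\ref{a-star}), $\alpha$ takes the value $u_0$. There is then a solution with $H=0$ that has a maximum $u(0)=u_0$ and descends monotonically to negative values on both sides of it. Reflecting $x$ if necessary, we can assume $w=u'''(0)\ge0$.

We have $F(u_0)=\gamma u_0^2$, and for $u_0/\sqrt3\le u\le u_0$,
\begin{equation*}
F'(u)=2\gamma u+\tfrac13u(u^2-u_0^2)(3u^2-u_0^2)\le2\gamma u_0 .
\end{equation*}
Variation of constants in (\ref{ode}) gives
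\begin{equation*}
\begin{aligned}
u'(x)&=-u_0\sqrt\gamma\sin\sqrt2x+\frac w2(1-\cos\sqrt2x)\\
&\quad-\frac12\int_0^x\big(1-\cos\sqrt2(x-t)\big)F'(u(t))dt .
\end{aligned}
\end{equation*}
For $x>0$, as long as $u$ remains in $[u_0/\sqrt3,u_0]$, it follows that
\begin{equation*}
\frac{u'(x)}{u_0}\ge-\sqrt\gamma\sin\sqrt2x-\gamma\Big(x-\frac{\sin\sqrt2x}{\sqrt2}\Big),
\quad
\frac{u(x)}{u_0}\ge1-\sqrt{2\gamma}-\frac{\gamma x^2}{2}.
\end{equation*}
For $x\le x_1:=3\pi/(2\sqrt2)<3.4$, the second bound exceeds $0.68>1/\sqrt3$. The lap therefore continues beyond $x_1$, and both bounds hold up to $x_1$. But the first gives $u'(x_1)\ge u_0\sqrt\gamma(1-4.2\sqrt\gamma)>0$, which is a contradiction.
\end{proof}

By Lemma \ref{open-lemma}, the set of accumulation points of $\mathcal{E}$ is open and closed in $(0,\nu_*)$. By Lemma \ref{obstruction-lemma} and Theorem \ref{maxwell-theorem}, $\mathcal{E}$ omits an interval with right endpoint $\nu_*$. We conclude that $\mathcal{E}$ has no accumulation points in $(0,\nu_*]$, so that $\mathcal{E}\cap[\epsilon,\nu_*)$ is finite for each $\epsilon>0$.

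\section{Proof of Theorem \ref{main-theorem}}\label{main-section}

Fix $\nu\notin\mathcal{E}$, and let $\tau_*$ be as in Lemma \ref{minimal-lemma}. We can choose $\tau_-<\tau_*<\tau_+$ and $\delta>0$ so that the following hold for $|\mu-\mu_M(\nu)|<\delta$. First, $G(\tau_-)<0<G(\tau_+)$. Second, for $\tau\in[\tau_-,\tau_+]$ we have $\alpha(\tau)\in U$ and $\alpha(\tau)<a_*$, and for $i\le0$ the amplitudes $\alpha(\tau+i)$ are increasing, with $\alpha'(\tau+i)>0$. We fix any such $\mu$.

We will use the following consequence of (\ref{jacobi}). While the amplitudes lie in $U$, a solution with $\xi_i\le0$ and $\xi_i<\xi_{i-1}$ continues to decrease strictly, and a solution with $\xi_i\ge0$ and $\xi_i\ge\xi_{i-1}$ continues to be non-decreasing.

\medskip
{\it The Front}. Since $G$ is analytic, it has a zero $\tau_1\in(\tau_-,\tau_+)$ of finite odd order at which it changes sign from negative to positive. The amplitudes $\alpha(\tau_1+i)$ increase to $a_*$ and define a front. For $i\ge0$, we write $\xi_i=\zeta_i+\chi_i$, where $\zeta$ is the solution of (\ref{jacobi}) tangent to the stable manifold with $\zeta_0=\xi_0$. Then $\zeta_i>0$, $\chi_0=0$, and $c_0\chi_1=G'(\tau_1)\ge0$. Hence $\chi_i\ge0$, and $\xi_i>0$ for all $i$. The first claim now follows from Lemma \ref{conjugate-lemma}.

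The map $T$ preserves the two sides of the local stable manifold, so we can increase $\tau_1$ by any positive integer without losing these properties.

\medskip
{\it The Pulses}. We use a theorem of Moser \cite{Moser1956}. Near a hyperbolic fixed point with positive multipliers, an analytic area-preserving map of the plane takes the form
\begin{equation*}
T(p,q)=\big(p\,\ell(pq),\,q/\ell(pq)\big),\quad\ell(0)=\lambda\in(0,1),
\end{equation*}
in suitable analytic coordinates, with $\ell$ analytic. We scale $p$ and $q$ so that $a-a_*=p+q$ to first order. The stable and unstable directions have slopes $S_{11}+\lambda^{\pm1}S_{12}$ in the $(a,w)$-plane, so $\tilde h'(a)-w$ is a positive multiple of $q$ near the fixed point.

Fix $j\in\{1,2\}$. To first order, $a\circ T^j-a$ equals $(\lambda^j-1)p+(\lambda^{-j}-1)q$. It is therefore a positive analytic multiple of $q-\phi(p)$, where $\phi$ is analytic and $\phi(p)=\lambda^jp+O(p^2)$.

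We increase $\tau_1$ so that $(\alpha(\tau_1),\omega(\tau_1))$ lies in a small neighborhood on which all of this is valid, and we let $(p(\tau),q(\tau))$ be the coordinates of $(\alpha(\tau),\omega(\tau))$. Then
\begin{equation*}
p(\tau_1)<0,\quad q(\tau)=c(\tau-\tau_1)^d(1+O(\tau-\tau_1)),
\end{equation*}
with $c>0$ and $d$ odd. For large $N$, let $\mathcal{J}_N$ be the small interval with right endpoint $\tau_1$ on which $-2|p(\tau_1)|\lambda^{2N}\le q\le0$. For $\tau\in\mathcal{J}_N$, we have $\ell^N=\lambda^N(1+o(1))$, where $\ell=\ell(p(\tau)q(\tau))$. In particular, the first $N+2$ iterates remain in the neighborhood. It follows that $\alpha(\tau+N+j)-\alpha(\tau+N)$ is a positive analytic multiple of
\begin{equation*}
\Delta_N(\tau)=q(\tau)-\ell^N\phi\big(p(\tau)\ell^N\big).
\end{equation*}
On $\mathcal{J}_N$, the function $\ell^N\phi(p\ell^N)$ equals $\lambda^jp(\tau_1)\lambda^{2N}(1+o(1))$, and its derivative is $O(N\lambda^{2N})$. So $\Delta_N$ is negative at the left endpoint of $\mathcal{J}_N$ and positive at $\tau_1$. At a zero $\tau_N$, $|q(\tau_N)|$ is comparable to $\lambda^{2N}$, and therefore
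\begin{equation*}
\Delta_N'(\tau_N)\ge c'\lambda^{2N(1-1/d)}-CN\lambda^{2N}>0
\end{equation*}
for large $N$. We note that this does not require $d=1$.

With $a_i=\alpha(\tau_N+i)$ and $\xi_i=\alpha'(\tau_N+i)$, we have shown that
\begin{equation}\label{crossing}
a_{N+j}=a_N,\quad\xi_{N+j}>\xi_N .
\end{equation}
By {\bf (R)}, these amplitudes define a pulse, which is odd for $j=1$ and even for $j=2$.

Choose $\vartheta>0$ below $U$ and different from all amplitudes of the front, and let $i_0$ be the first index at which these amplitudes exceed $\vartheta$. Since $\tau_N\to\tau_1$, the pulse has exactly $K=2(N-i_0)+j+1$ amplitudes greater than $\vartheta$ when $N$ is large. As $N$ and $j$ vary, $K$ takes every large value, and this gives the second claim.

\medskip
{\it The Conjugate Points}. For large $N$, we have $\xi_i>0$ for $i\le0$, by continuity. Suppose there is a first index $l\le N+j$ with $\xi_l\le0$. Then $\xi$ decreases strictly from $l-1$ to $N+j$. If $l\le N+1$, this gives $\xi_{N+j}<\xi_N$. If $l=N+2$, then $\xi_{N+2}\le0<\xi_N$. Both contradict (\ref{crossing}), so $\xi_i>0$ for $i\le N+j$.

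By symmetry, $\tilde\xi_i=\xi_{2N+j-i}$ also solves (\ref{jacobi}), and it is positive for $i\ge N$. The quantity
\begin{equation*}
c_i(\xi_{i+1}\tilde\xi_i-\xi_i\tilde\xi_{i+1})
\end{equation*}
is independent of $i$. At $i=N$, it equals $c_N(\xi_{N+1}^2-\xi_N^2)$ if $j=1$, and $c_N\xi_{N+1}(\xi_{N+2}-\xi_N)$ if $j=2$, so it is positive by (\ref{crossing}). Hence $\xi_i/\tilde\xi_i$ is strictly increasing for $i\ge N$, and $\xi_i>0$ for all $i$. By Lemma \ref{conjugate-lemma}, the pulse has no conjugate points, and $\mathcal{L}\ge0$.

\medskip
{\it Stability}. The solutions of the linearized equation that decay at $-\infty$ are spanned by $u'$ and $v=\partial_\tau u$. Those that decay at $+\infty$ are spanned by $u'$ and the reflection of $v$ about the center of the pulse. If $v$ were in the latter space, then evaluation at the extrema $x_i$ would show that $\xi$ is a multiple of $\tilde\xi$, which it is not. So $\ker\mathcal{L}$ is spanned by $u'$.

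The essential spectrum of $\mathcal{L}$ is $[\mu,\infty)$, so the rest of the spectrum is bounded away from $0$. For a translation-invariant semilinear parabolic equation, an algebraically simple eigenvalue at $0$, together with such a gap, implies exponential stability with asymptotic phase (see Section 5.1 of \cite{He1981} or Chapter 4 of \cite{KP2013}). This completes the proof.
\hfill$\square$

\section{Proof of Theorem \ref{snaking-theorem}}\label{snaking-section}

We fix $\nu\in(0,4/\sqrt3)\backslash\mathcal{E}$, so that {\bf (A)} holds for all $\mu\ge0$. We will say that $\tau$ is {\it ascending} if $\alpha(\tau+i)$ is defined for all $i\in\mathbb{Z}$ and is non-decreasing in $i$. By {\bf (R)}, the sequence is then strictly increasing. If it is also bounded, it converges to a zero of $f$. By (\ref{f-sigma}) and Lemma \ref{convexity-lemma}, $f(a)>0$ for large $a$, locally uniformly in $\mu$.

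\subsection{Two Obstructions}

\begin{lemma}\label{phase-lemma}
For each $\mu>0$ there is a $\tau$ that either is not ascending or has unbounded amplitudes.
\end{lemma}

\begin{proof}
Suppose that every $\tau$ is ascending, with bounded amplitudes.

If $\mu>\mu_M(\nu)$, then $S(a,a)>0$ for all $a$. We apply Lemma \ref{minimizer-lemma} with $R$ larger than every zero of $f$. The minimizer reaches $R$, so $\alpha$ takes the value $R$, and this is impossible.

If $\mu=\mu_M(\nu)$, then $f$ has no zeros beyond $a_*$. Every sequence that enters $U$ then stays in $U$, so $G\equiv0$. This contradicts Lemma \ref{minimal-lemma}.

If $\mu<\mu_M(\nu)$, then $\sigma(0)>0>\min\sigma$. Let $R^2$ be the smaller zero of $\sigma$. Then $S(R,R)=0$, and $f(R)<0$ by convexity. The minimizer in Lemma \ref{minimizer-lemma} therefore reaches $R$ at some index $n$, and satisfies (\ref{endpoint}). Comparing with (\ref{recurrence}), we see that $b=\alpha(\tau+n+1)$ satisfies $S_1(R,b)\ge S_1(R,R)$. Hence $b\le R$, and the sequence is not strictly increasing.
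\end{proof}

\begin{lemma}\label{small-lemma}
If $\mu>0$ is sufficiently small, then no $\tau$ is ascending.
\end{lemma}

\begin{proof}
Let $\hat S(a,b;y,\mu)$ denote the action of a lap for the potential $u^2P(yu^2)$, and set $\Theta(r,y,\mu)=\hat S_1(1,r;y,\mu)$. This function is analytic, with $\Theta_r<0$, and by scaling $S_1(a,b)=a\Theta(b/a,a^2,\mu)$. With $r_i=a_{i+1}/a_i$ and $y_i=a_i^2$, (\ref{recurrence}) becomes
\begin{equation}\label{ratio}
\Theta(r_i,y_i,\mu)+\Theta(1/r_{i-1},y_i,\mu)=0 .
\end{equation}
By (\ref{f-sigma}), $\Theta_y(1,0,0)=2\sigma'(0)<0$. We fix $y_0>0$ so that $\Theta_y<0$ for $0\le y\le y_0$ and $(r,\mu)$ near $(1,0)$.

For $y=\mu=0$, the function $\hat S$ is symmetric and homogeneous of degree $2$, and the lap from $1$ to $-1$ is $\cos x$. Hence $\varsigma(r):=\hat S(1,r;0,0)=c(r-1)^2+O(|r-1|^3)$, where $2c=-\hat S_{12}(1,1;0,0)>0$. By Euler's identity,
\begin{equation*}
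\Theta(r,0,0)+\Theta(1/r,0,0)=2\varsigma-(r-1/r)\varsigma'=-2c(r-1)^2+O(|r-1|^3).
\end{equation*}
We can therefore fix $\bar r\in(1,\sqrt2)$ close enough to $1$ that
\begin{equation*}
\begin{aligned}
\Theta(\bar r,y,\mu)+\Theta(1/\bar r,y,\mu)&<0,\quad0\le y\le y_0,\\
\Theta(1,y,\mu)+\Theta(1/\bar r,y,\mu)&<0,\quad y_0/2\le y\le y_0,
\end{aligned}
\end{equation*}
for $\mu=0$, and so for all small $\mu$. For small $\mu>0$, we also have $\Lambda<\bar r$.

Suppose $\tau$ is ascending. Since $r_i\to\Lambda$ as $i\to-\infty$, the first inequality and (\ref{ratio}) show by induction that $r_i<\bar r$ as long as $y_i\le y_0$. The sequence $y_i$ then cannot jump over $[y_0/2,y_0]$. It cannot enter this interval either, since the second inequality would give $r_i<1$. So $a_i$ increases to a zero $\bar a$ of $f$ with $\bar a^2\le y_0/2$, and there
\begin{equation*}
(S_{11}+S_{12})(\bar a,\bar a)=f'(\bar a)=2\bar a^2\Theta_y(1,\bar a^2,\mu)<0 .
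\end{equation*}
Expanding (\ref{recurrence}) about $\bar a$, we find that the positive numbers $d_i=\bar a-a_i$ satisfy $d_{i+1}+d_{i-1}<2d_i$ for large $i$. A positive, strictly decreasing sequence cannot be concave for all large $i$, so we have a contradiction.
\end{proof}

\subsection{The Branch}

Fix $j\in\{1,2\}$, and let $\mu_1$ be as in Lemma \ref{small-lemma}. Consider the points $(\tau,\mu)$, $\mu>0$, for which $\alpha(\tau+j)$ is defined and $\alpha(\tau+i)$ is strictly increasing for $i\le j-1$. Let $\mathcal{O}$ be the set of such points with $\alpha(\tau+j)>\alpha(\tau)$, and let $\mathcal{Z}$ be the set of those with $\alpha(\tau+j)=\alpha(\tau)$. By {\bf (R)}, each point of $\mathcal{Z}$ gives a pulse, which is odd for $j=1$ and even for $j=2$. The set $\mathcal{O}$ is open, and it contains all points with $\tau$ sufficiently negative, locally uniformly in $\mu$.

We claim that $\mathcal{O}\cup\mathcal{Z}$ is closed in the half-plane $\mu>0$. At a limit point, the amplitudes up to index $j$ are defined, by induction and the last claim of Lemma \ref{lap-lemma}, and they satisfy the weak inequalities. If $\alpha(\tau+i-1)=\alpha(\tau+i)$ for a first $i\le j-1$, then {\bf (R)} gives $\alpha(\tau+i+1)=\alpha(\tau+i-2)<\alpha(\tau+i-1)$, and this violates one of the weak inequalities. The claim follows.

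In particular, $\mathcal{Z}$ is closed and contains the boundary of $\mathcal{O}$. Locally it is the zero set of an analytic function, so its interior is open and closed, and hence empty. By the local structure of planar analytic sets, $\mathcal{Z}_1:=\mathcal{Z}\cap\{\mu\ge\mu_1\}$ is a locally finite graph. Also, every pulse satisfies
\begin{equation*}
\int_{\mathbb{R}}\big((u''+u)^2+u^2(\mu-\nu u^2+u^4)\big)dx=0,
\end{equation*}
so $\mu<\nu^2/4$ on $\mathcal{Z}$.

On the line $\mu=\mu_1$, the set $\mathcal{O}\cup\mathcal{Z}$ is bounded above in $\tau$. Otherwise, we could take $\tau_k\to\infty$ in this set, convergent modulo $1$, and the limit would be ascending. This line thus meets only finitely many components of $\mathcal{Z}_1$. If they were all bounded, we could travel along the line from left to right, making a detour around each of them in the half-plane $\mu\ge\mu_1$. The resulting path would leave $\mathcal{O}$ without meeting $\mathcal{Z}$, and this is impossible. One of the components is therefore unbounded, and it contains a path $(\tau(s),\mu(s))$ with $\mu(0)=\mu_1$ and $\tau(s)\to+\infty$.

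Let $u_s$ be the corresponding pulses, centered at $0$. They depend continuously on $s$ in $H^4(\mathbb{R})$, since their exponential decay is locally uniform. At the largest amplitude $\hat a$, (\ref{recurrence}) and $S_{12}<0$ give $f(\hat a)\le0$, so the amplitudes are bounded uniformly in $s$. The number of amplitudes above a fixed small height tends to infinity with $\tau(s)$, and so $\|u_s\|_{L^2}\to\infty$.

Finally, suppose $\mu(s)\to\bar\mu$. Given any $\bar\tau$, there are values $s_k\to\infty$ with $\tau(s_k)=\bar\tau+k$. Passing to the limit, we find that for $\mu=\bar\mu$ the value $\bar\tau$ is ascending, with bounded amplitudes. Since $\bar\tau$ was arbitrary, this contradicts Lemma \ref{phase-lemma}. Hence $\mu(s)$ has no limit, and Theorem \ref{snaking-theorem} is proved.
\hfill$\square$

\end{document}
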